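\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\topc}{top}
\newcommand{\tO}{\widetilde O}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\bv}[1]{{\bf #1}}
\begin{document}
\title{Transformations of Matrix Structures Maintain\\
the Characteristic Polynomial in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The determinant of an $n\times n$ matrix can be maintained in subquadratic time
per change of an entry. For the characteristic polynomial the known algorithms
take at least quadratic time, even on generic matrices. We break this barrier
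deterministically, for all matrices over all fields. Our main step transforms any
rank-one perturbation of a Frobenius matrix back into a Frobenius matrix by means of a
structured multiplier, which we construct and apply in nearly linear time.
As a result we maintain the characteristic polynomial and all invariant factors by using
$\tO(n^{(\omega+1)/2})$ field operations per update in the worst case, where $\omega$ is an
exponent of matrix multiplication. For matrices with few invariant factors we
convert long products of our multipliers into Toeplitz-like matrices and decrease the
bound to $\tO(n^{1+1/(4-\omega)})$. For $\omega<2.372$ the two bounds are $O(n^{1.686})$ and
$O(n^{1.615})$. The second one improves the bound $O(n^{1.673})$ for fully dynamic exact
distances in unweighted digraphs, and the first one supports fully dynamic exact
matching. As $\omega\to2$ both exponents tend to $3/2$, which is optimal under a known conjecture.
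\end{abstract}

\paragraph{Keywords:}
Transforms of matrix structures, Displacement rank, Dynamic algorithms,
Characteristic polynomial, Frobenius form, Distance oracles, Exact matching

\paragraph{AMS Subject Classification:}
15A21, 15B05, 68Q25, 68W30, 05C85

\section{Introduction}

\begin{table}[ht]
\caption{The cost of one update. Here $r$ is the number of invariant factors,
and the decimal exponents assume $\omega<2.372$.}
\label{t1}
\begin{center}
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l}
Task & Earlier bound & This paper\\ \hline
Frobenius form with its multipliers, & $\tO(rn^2)$ \cite{FS11} & $\tO(n^2)$\\
\quad rank-one updates & & \\ \hline
Characteristic polynomial, & $\tO(\min\{rn^2,n^\omega\})$ & $O(n^{1.686})$\\
\quad entry updates, any matrix & \cite{FS11}, \cite{S01} & \\ \hline
The same for $r=1$ & $\tO(n^2)$ \cite{FS11}, \cite{KS23} & $O(n^{1.615})$\\ \hline
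Exact distances in a digraph, & $O(n^{1.673})$ \cite{KS23} & $O(n^{1.615})$\\
\quad edge updates and queries & & \\ \hline
Exact matching, edge updates & $\tO(n^\omega)$, from scratch & $O(n^{1.686})$
\end{tabular}
\end{center}
\end{table}

Table \ref{t1} lists the tasks studied in this paper, the best earlier bounds known to
us, and our bounds. In each task the input undergoes a sequence of small changes,
which are not known in advance, and the output is due after every change.

Suppose the input is an $n\times n$ matrix $A$ and an update changes one of its entries.
Sankowski \cite{S04} maintained the determinant in subquadratic time, and van den Brand,
Nanongkai and Saranurak \cite{BNS19} decreased the time to $O(n^{1.407})$.
Such algorithms underlie many fast dynamic algorithms for graphs. They do not help with the
characteristic polynomial $\det(xI-A)$, since running them at $n$ values of $x$ costs more
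than starting from scratch.

The first dynamic algorithm for this polynomial is due to Frandsen and Sankowski
\cite{FS11}. It is randomized and handles a rank-one update in $O(rn^2\log n)$
operations, where $r$ is the number of invariant factors of the matrix and can be as large as $n$.
For entry updates the same paper proves a lower bound of order $n$ and leaves open the
gap between linear and quadratic time. Karczmarz and Sankowski \cite{KS23} gave another
randomized $\tO(n^2)$ algorithm for rank-one updates in the case $r=1$. They also used the
Frobenius form to maintain exact distances in unweighted digraphs in time $O(n^{1.673})$, improving
on the bound $O(n^{1.704})$ of \cite{BFN22}. These two papers are the closest to ours.
Both rewrite dense $n\times n$ matrices when they update the normal form, and we know of no earlier
subquadratic bound for the characteristic polynomial, even for $r=1$.

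We obtain such a bound by applying Pan's method of transforming matrix structures
\cite{P90}, \cite{P13}. In that method a structure is specified by a pair of operator matrices $(A,B)$
for which the displacement $AM-MB$ of a matrix $M$ has small rank. Multiplication by a structured matrix
replaces one operator matrix by another at the price of a small increase of this rank.
One can therefore move a problem into the class where it is solved most easily.
Pan uses fixed multipliers to move among the Toeplitz, Hankel, Vandermonde and Cauchy classes.
Our operator matrices are the successive Frobenius forms of the changing input.
If $F$ is such a form and $F'$ is the Frobenius form of $F+\bv u\bv v^T$, then every matrix $T$
with $T(F+\bv u\bv v^T)T^{-1}=F'$ satisfies
\begin{equation}\label{eqdisp}
F'T-TF=(T\bv u)\bv v^T.
\end{equation}
Thus an update amounts to a transformation by a multiplier of displacement rank at most $1$.
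For diagonal operator matrices with disjoint spectra, (\ref{eqdisp}) would define a Cauchy-like matrix,
as in the rank-one modification of the symmetric eigenproblem \cite{BNS78}, \cite{GE94}.

The difficulty is that $F$ and $F'$ can share many eigenvalues, and they must do so if $r$ is large.
Then (\ref{eqdisp}) does not determine $T$, and its solutions can depend on the order of $n^2$ parameters.
Our main technical result, Theorem \ref{thone}, computes $F'$ in nearly linear time for every $F$, $\bv u$ and
$\bv v$. It also selects a solution $T$ such that $T$ and $T^{-1}$ can be multiplied by a vector
in nearly linear time. This at once removes the factor $r$ and the randomization from the bound of \cite{FS11}.

For entry updates we never form the multipliers. We keep a list of them, pass two vectors through
the list at each update, and from time to time start a new list. Restarting from scratch yields the bound
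$\tO(n^{(\omega+1)/2})$ for all matrices (Theorem \ref{thall}). If $r\le k$, then a product of $k$ multipliers is a
Toeplitz-like matrix of displacement rank at most $3k$. This gives a cheaper restart and the bound
$\tO(n^{1+1/(4-\omega)})$ (Theorem \ref{thfew}).

The table uses the bound $\omega<2.372$ of \cite{ADV25}, so that it compares with \cite{KS23} on nearly equal terms.
The recent preprint \cite{O26} allows any $\omega>9/4$ in characteristic $0$. Then our exponents become
$13/8+\epsilon$ and $11/7+\epsilon$ for any $\epsilon>0$, also in the applications to graphs.
Faster matrix multiplication decreases the exponent $1.673$ as well, but it does not affect the
quadratic bounds of the table. We show that an exponent below $3/2$ for the characteristic polynomial
would refute a conjecture of \cite{BNS19}. For $\omega>2$ a gap remains between this value and our exponents.
Our matrix algorithms assume exact arithmetic, and we make no claim about their numerical stability.

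The paper proceeds as follows. Section \ref{sdef} collects the definitions and the known results that we use.
Section \ref{squo} treats the quotient of a module by a single vector and the dual problem.
Section \ref{sone} combines the two to construct our multipliers, and Section \ref{sdyn} turns the multipliers into
dynamic algorithms. Section \ref{sapp} covers the applications, Section \ref{slow} the barrier at
$3/2$, and Section \ref{scnc} some remaining questions.

\section{Some definitions and basic facts}\label{sdef}

Throughout, $\K$ is a field and $R=\K[x]$. A ``flop'' is an arithmetic operation or a zero test in $\K$.
The notation $\tO(\cdot)$ hides a fixed power of $\log n$, and our bounds also cover the bookkeeping on a random
access machine. We fix $\omega$, $2<\omega<3$, such that $O(n^\omega)$ flops suffice to multiply two
$n\times n$ matrices over $\K$. The coordinate vectors are $\bv e_1,\dots,\bv e_n$, and $J$ is the matrix that
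reverses their order. Greatest common divisors are monic.

\subsection{Polynomials and linear circuits}

For polynomials of degree at most $d$, one can compute products, quotients, remainders, greatest
common divisors and modular inverses in $\tO(d)$ flops over any field \cite[Chapters 8, 9 and 11]{GG13}.

{\bf Fast matrices.} A {\em linear circuit} is a straight-line program made of additions and
multiplications by constants from $\K$. We call a matrix with $O(n)$ rows and columns {\em fast} if it is given
by a linear circuit of size $\tO(n)$ that multiplies it by a vector. To compute a fast matrix means to write down
this circuit. Multiplication by a fixed polynomial and division with remainder by a fixed polynomial, in degrees
at most $d$, have linear circuits of size $\tO(d)$, which can be written down in $\tO(d)$ flops.
A product of a bounded number of fast matrices is fast, and by the next theorem so is the transpose of a fast matrix.

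\begin{theorem}\label{thtr} (Transposition principle, see \cite[Section 13.2]{BCS97}.)
A linear circuit of size $s$ for an $m\times n$ matrix can be converted in time $O(s+m+n)$ into a linear
circuit of size $O(s+m+n)$ for its transpose.
\end{theorem}

The following operations are standard in the computation of normal forms (cf. \cite{S00}).

\begin{lemma}\label{lestab}
Let $a$, $a'$ and a monic $f$ be polynomials of degree at most $d$. In $\tO(d)$ flops one can compute

(i) a polynomial $t$ such that $\gcd(a+ta',f)=\gcd(a,a',f)$, and

(ii) a polynomial $t$ coprime to $f$ such that $a\equiv t\gcd(a,f) \pmod f$.
\end{lemma}
\begin{proof}
(i) After dividing by $\gcd(a,a',f)$ we may assume that this divisor is $1$. Let
$t=f/\gcd(a^d\bmod f,\,f)$, which is the largest monic divisor of $f$ coprime to $a$.
An irreducible factor of $f$ that divides $a$ divides neither $t$ nor $a'$. One that does not divide $a$
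divides $t$. In both cases it does not divide $a+ta'$.

(ii) Write $g=\gcd(a,f)$. Since $a/g$ and $f/g$ are coprime, part (i) gives $s$ such that
$t=a/g+sf/g$ is coprime to $f$. Clearly $tg\equiv a\pmod f$.
\end{proof}

\subsection{Frobenius matrices}

\begin{definition}
A {\em chain} is a sequence $\bv f=(f_1,\dots,f_r)$ of monic nonconstant polynomials such that $f_{i+1}$ divides
$f_i$ for all $i<r$. Its {\em degree} is $n=\sum_i\deg f_i$. We write
$$\M_{\bv f}=R/(f_1)\oplus\dots\oplus R/(f_r)$$
and identify this module with $\K^n$ by listing the coefficients of the remainders.
The {\em Frobenius matrix} $F_{\bv f}$ is the matrix of multiplication by $x$ in $\M_{\bv f}$.
\end{definition}

The matrix $F_{\bv f}$ is block diagonal, and its blocks are the companion matrices of $f_1,\dots,f_r$.
Its minimal polynomial is $f_1$ and its characteristic polynomial is $f_1\cdots f_r$.
Every square matrix is similar to exactly one Frobenius matrix $F_{\bv f}$, and the $f_i$ are its {\em invariant factors}.
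For $\bv b\in\M_{\bv f}$, the submodule $R\bv b$ is the span of the vectors $F_{\bv f}^j\bv b$, $j\ge0$.

\begin{theorem}\label{thsto} (See \cite{S01}.)
For any $n\times n$ matrix $A$ over any field, a deterministic algorithm computes in $\tO(n^\omega)$ flops a
chain $\bv f$ and a nonsingular matrix $W$ such that $WAW^{-1}=F_{\bv f}$.
\end{theorem}

For a monic polynomial $f$ of degree $d$, let $\topc_f(a)$ be the coefficient of $x^{d-1}$ in $a\bmod f$. Write
$$H_f=\big(\topc_f(x^{i+j})\big)_{i,j=0}^{d-1},\qquad H_{\bv f}=\diag(H_{f_1},\dots,H_{f_r}).$$

\begin{lemma}\label{lebasic}
Let $\bv f$ be a chain of degree $n$, let $F=F_{\bv f}$, and let $\bv b\in\K^n$.

(i) The matrix $H_{\bv f}$ is symmetric and nonsingular, and $H_{\bv f}F=F^TH_{\bv f}$.

(ii) The matrices $H_{\bv f}$, $H_{\bv f}^{-1}$ and
$K_l(\bv b)=(\bv b~|~F\bv b~|~\dots~|~F^{l-1}\bv b)$, for $l\le n$, can be computed as fast matrices in $\tO(n)$ flops.
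\end{lemma}
\begin{proof}
The block $H_f$ is the matrix of the symmetric form $(a,a')\mapsto\topc_f(aa')$, for which multiplication by $x$ is
self-adjoint. Furthermore $H_fJ$ is the unit lower triangular Toeplitz matrix defined by the expansion of $x^d/f$ in
powers of $1/x$. Hence $H_f$ is nonsingular, and each of $H_f$ and $H_f^{-1}$ is applied by a reversal and a
truncated polynomial product.

The matrix $K_l(\bv b)$ maps a polynomial $a$ of degree less than $l$ to $(ab_i\bmod f_i)_{i=1}^r$.
Compute $a_1=a\bmod f_1$ and $a_{i+1}=a_i\bmod f_{i+1}$ for $i<r$, and then all the products $a_ib_i\bmod f_i$.
The total cost is $\tO(n)+\sum_i\tO(\deg f_i)=\tO(n)$.
\end{proof}

\subsection{Toeplitz-like matrices}

Let $Z_e$ be the companion matrix of $x^n-e$. A {\em generator of length} $\alpha$ for a matrix $D$ is a pair of
$n\times\alpha$ matrices $X$ and $Y$ such that $D=XY^T$. Since $x^n-1$ and $x^n$ are coprime, an $n\times n$
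matrix $S$ is determined by its displacement $Z_1S-SZ_0$. It is called {\em Toeplitz-like} if this displacement
has a short generator \cite{KKM79}, \cite{P13}.

\begin{theorem}\label{thbjs} (See \cite{BJS08}, \cite{BJMS17}.)
Given a generator of length $\alpha\le n$ for $Z_1S-SZ_0$ or for $Z_0S-SZ_1$, one can multiply $S$ by an
$n\times\alpha$ matrix deterministically in $\tO(\alpha^{\omega-1}n)$ flops.
\end{theorem}

It follows that $SW$ and $WS$ can be computed in $\tO(n^2\alpha^{\omega-2})$ flops for any $n\times n$ matrix $W$.
For $SW$, split $W$ into $\lceil n/\alpha\rceil$ blocks of columns. For $WS$, transpose the product and use
$JZ_e^TJ=Z_e$, which shows that $JS^TJ$ has a displacement generator of the same length.

\section{Quotients and submodules defined by one vector}\label{squo}

A homomorphism between two modules $\M_{\bv f}$ and $\M_{\bv g}$ can be a dense matrix with no useful structure.
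We show that the projection onto the quotient by one vector can always be chosen fast. The normal form of a vector reached
in Stage 1 below is known from the description of orbits in finite abelian groups (cf. \cite{DP11}).
What matters here is that two sweeps over neighboring blocks suffice to reach it.

\begin{theorem}\label{thquo}
Given a chain $\bv f$ of degree $n$ and a vector $\bv b\in\M_{\bv f}$, one can compute in $\tO(n)$ flops a chain $\bv g$
and fast matrices $\Pi$ and $\Sigma$ such that
$$\Pi F_{\bv f}=F_{\bv g}\Pi,\qquad \ker\Pi=R\bv b,\qquad \Pi\Sigma=I.$$
\end{theorem}
\begin{proof}
{\em Stage 1: normalization of $\bv b$.}
For $t\in R$ consider the following maps, each of which changes one component of $\bv m=(m_1,\dots,m_r)\in\M_{\bv f}$:
\begin{align}
m_{i+1}&\leftarrow m_{i+1}+tm_i \bmod f_{i+1},\label{eqdown}\\
m_i&\leftarrow m_i+t\,(f_i/f_{i+1})\,m_{i+1} \bmod f_i,\label{equp}\\
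m_i&\leftarrow tm_i \bmod f_i,\quad\text{where }\gcd(t,f_i)=1.\label{eqscale}
\end{align}
They are well defined because $f_{i+1}$ divides $f_i$. Each is an automorphism of the module, has an inverse of the same
form, and has a circuit of size $\tO(\deg f_i)$. We apply a sequence of these maps to $\bv b$ and write
$d_i=\gcd(b_i,f_i)$ for the current vector.

First apply (\ref{eqdown}) for $i=1,\dots,r-1$, choosing $t$ by part (i) of Lemma \ref{lestab}.
The $i$th step replaces $d_{i+1}$ by $\gcd(b_{i+1},b_i,f_{i+1})=\gcd(d_{i+1},d_i)$.
After this sweep $d_{i+1}$ divides $d_i$ for all $i<r$.

Next apply (\ref{equp}) for $i=r-1,\dots,1$, choosing $t$ in the same way. This step replaces $d_i$ by
$$\gcd\big(b_i,\,(f_i/f_{i+1})b_{i+1},\,f_i\big)=\gcd\big(d_i,\,(f_i/f_{i+1})d_{i+1}\big).$$
Here $d_{i+1}$ already has its final value. That value divides the value of $d_{i+1}$ after the first sweep, and hence
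it divides both arguments on the right. Therefore after the second sweep
\begin{equation}\label{eqnorm}
d_{i+1}\mid d_i\qquad\text{and}\qquad (d_i/d_{i+1})\mid(f_i/f_{i+1})\qquad\text{for all }i<r.
\end{equation}
Finally use (\ref{eqscale}) and part (ii) of Lemma \ref{lestab} to turn each $b_i$ into $d_i$ modulo $f_i$.
Let $\Theta$ be the composition of all these maps. We have spent $\sum_i\tO(\deg f_i)=\tO(n)$ flops,
the matrices $\Theta$ and $\Theta^{-1}$ are fast, and $\Theta$ maps the input vector to $\bv d=(d_1,\dots,d_r)$.

{\em Stage 2: the quotient by $\bv d$.} Write
$$q_i=d_i/d_{i+1}\quad\text{and}\quad g_i=q_if_{i+1}\quad\text{for }i<r,\qquad g_r=d_r.$$
By (\ref{eqnorm}) we have $f_{i+1}\mid g_i\mid f_i$ for $i<r$, and also $g_r\mid f_r$.
So the $g_i$ form a chain $\bv g$ once we drop those equal to $1$, which contribute zero summands. Define
$\Pi_0:\M_{\bv f}\to\M_{\bv g}$ by
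$$(\Pi_0\bv m)_i=m_i-q_im_{i+1}\bmod g_i\quad\text{for }i<r,\qquad(\Pi_0\bv m)_r=m_r\bmod g_r.$$
This is a well defined homomorphism, because $g_i$ divides both $f_i$ and $q_if_{i+1}$.

For polynomials $c_i$ with $\deg c_i<\deg g_i$, define $\bv m=\Sigma_0\bv c$ by
$$m_r=c_r,\qquad m_i=c_i+q_im_{i+1}\quad\text{for }i=r-1,\dots,1.$$
If $\deg m_{i+1}<\deg g_{i+1}\le\deg f_{i+1}$, then $\deg m_i<\deg g_i$, so by induction this bound holds for all $i$.
Thus $\Pi_0$ and $\Sigma_0$ are fast, and $\Pi_0\Sigma_0=I$.

In particular $\Pi_0$ is onto, and its kernel has dimension
$$n-\sum_i\deg g_i=\deg f_1-\deg d_1.$$
This kernel contains $R\bv d$, since $\Pi_0\bv d=\bv 0$. The first components of the vectors of $R\bv d$ already
span a space of dimension $\deg f_1-\deg d_1$. Hence $\ker\Pi_0=R\bv d$.
It remains to write $\Pi=\Pi_0\Theta$ and $\Sigma=\Theta^{-1}\Sigma_0$.
\end{proof}

Transposition gives the dual result, once the Hankel multipliers $H_{\bv f}$ have restored the operator matrices.

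\begin{corollary}\label{cosub}
Given a chain $\bv f$ of degree $n$ and a vector $\bv c\in\K^n$, write
$$\Y=\{\bv m:~\bv c^TF_{\bv f}^j\bv m=0\text{ for all }j\ge0\}.$$
One can compute in $\tO(n)$ flops a chain $\bv g$ and fast matrices $\Gamma$ and $\Lambda$ such that
$F_{\bv f}\Gamma=\Gamma F_{\bv g}$, the range of $\Gamma$ is $\Y$, and $\Lambda\Gamma=I$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thquo} to $\bv b=H_{\bv f}^{-1}\bv c$ and write
$$\Gamma=H_{\bv f}^{-1}\Pi^TH_{\bv g},\qquad\Lambda=H_{\bv g}^{-1}\Sigma^TH_{\bv f}.$$
These matrices are fast by Theorem \ref{thtr} and Lemma \ref{lebasic}, and $\Lambda\Gamma=I$. Also
$$F_{\bv f}\Gamma=H_{\bv f}^{-1}F_{\bv f}^T\Pi^TH_{\bv g}=H_{\bv f}^{-1}\Pi^TF_{\bv g}^TH_{\bv g}=\Gamma F_{\bv g}.$$
Finally $\bv c^TF_{\bv f}^j\bv m=(F_{\bv f}^j\bv b)^TH_{\bv f}\bv m$. So $\bv m\in\Y$ if and only if
$H_{\bv f}\bv m$ is orthogonal to $\ker\Pi$, that is, lies in the range of $\Pi^T$.
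\end{proof}

\section{Transformation of a perturbed Frobenius matrix}\label{sone}

Thompson \cite{T80} described which invariant factors can result from a rank-one perturbation.
We compute them, together with a multiplier, in nearly linear time. To do this we enlarge the module by one block,
pass to a submodule by Corollary \ref{cosub}, and pass to a quotient by Theorem \ref{thquo}.

\begin{theorem}\label{thone}
Given a chain $\bv f$ of degree $n$ and vectors $\bv u,\bv v\in\K^n$, a deterministic algorithm computes in $\tO(n)$ flops
a chain $\bv f'$ and fast matrices $T$ and $T^{-1}$ such that
$$T\,(F_{\bv f}+\bv u\bv v^T)\,T^{-1}=F_{\bv f'}.$$
\end{theorem}
\begin{proof}
Write $F=F_{\bv f}$, $h=f_1$ and $l=\deg h$.

(a) {\em An auxiliary map.} Since $h(F)=0$, the expression
$$w(\bv m)=h(x)\,\bv v^T(xI-F)^{-1}\bv m$$
is a polynomial of degree less than $l$ for every $\bv m\in\K^n$. The identity $x(xI-F)^{-1}=I+(xI-F)^{-1}F$ gives
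\begin{equation}\label{eqw}
x\,w(\bv m)=w(F\bv m)+(\bv v^T\bv m)\,h.
\end{equation}
Expansion in powers of $1/x$ shows that $w(\bv m)$ is the polynomial part of
$h(x)\sum_{j<l}(\bv v^TF^j\bv m)x^{-j-1}$. By Lemma \ref{lebasic} the $l$ coefficients of this sum form the vector
$K_l(H_{\bv f}^{-1}\bv v)^TH_{\bv f}\bv m$. Hence the linear map $w$ is fast.

(b) {\em The enlarged module.} The polynomial $p=h-w(\bv u)$ is monic of degree $l$, and
$\bv f^+=(hp,f_1,\dots,f_r)$ is a chain of degree $n+2l\le3n$. Write the elements of $\M_{\bv f^+}$ as pairs
$(a,\bv m)$ with $\deg a<2l$ and $\bv m\in\M_{\bv f}$. By (\ref{eqw}) the map
$$\psi(a,\bv m)=a-w(\bv m)\bmod h$$
is a module homomorphism onto $R/(h)$. Its kernel $\Y$ has dimension $n+l$. Define
$$\bv y=(-p,\bv u),\qquad\Phi\bv m=(w(\bv m),\bv m),\qquad\Psi(a,\bv m)=\bv m+q(F)\bv u,$$
where $q$ is the quotient in the division of $a$ by $p$. The vectors $\bv y$ and $\Phi\bv m$ lie in $\Y$.
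The matrix $\Phi$ is fast by part (a), and $\Psi$ is fast by Lemma \ref{lebasic}, since $\deg q<l$.

For $\bv z=(a,\bv m)\in\Y$ we have $\bv z+q\bv y=(a\bmod p,\,\Psi\bv z)$. This vector lies in $\Y$, so its first component
is congruent to $w(\Psi\bv z)$ modulo $h$. Both polynomials have degree less than $l$, so they are equal. Thus
\begin{equation}\label{eqret}
\Phi\Psi\bv z-\bv z\in R\bv y\qquad\text{for all }\bv z\in\Y.
\end{equation}
It follows that $\Y=\Phi\K^n+R\bv y$. Since $h\bv y=\bv 0$, the second summand has dimension at most $l$.
Comparing dimensions, we obtain
\begin{equation}\label{eqsum}
\Y=\Phi\K^n\oplus R\bv y\qquad\text{as vector spaces.}
\end{equation}
Furthermore $(h,\bv 0)=\Phi\bv u-\bv y$, and so (\ref{eqw}) implies that
\begin{equation}\label{eqint}
x\,\Phi\bv m=\Phi F\bv m+(\bv v^T\bv m)(h,\bv 0)=\Phi(F+\bv u\bv v^T)\bv m-(\bv v^T\bv m)\,\bv y.
\end{equation}
In other words, multiplication by $x$ in $\Y/R\bv y$ has the matrix $F+\bv u\bv v^T$.

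(c) {\em Return to the Frobenius form.} Define $\bv c$ by $\bv c^T\bv z=\topc_h(\psi(\bv z))$. This linear form is fast,
so Theorem \ref{thtr} yields the entries of $\bv c$ in $\tO(n)$ flops. We have
$\bv c^TF_{\bv f^+}^j\bv z=\topc_h(x^j\psi(\bv z))$. Since $H_h$ is nonsingular, these values vanish for all $j$
if and only if $\bv z\in\Y$. Corollary \ref{cosub}, applied to $\bv f^+$ and $\bv c$, therefore gives a chain $\bv g$ and a
module isomorphism $\Gamma:\M_{\bv g}\to\Y$, whose inverse is the restriction of $\Lambda$ to $\Y$.

Apply Theorem \ref{thquo} to $\bv g$ and the vector $\Lambda\bv y$, and denote its output by $\bv f'$, $\Pi$ and $\Sigma$.
The restriction of $\Pi\Lambda$ to $\Y$ is a module homomorphism onto $\M_{\bv f'}$ with kernel $R\bv y$. Write
$$T=\Pi\Lambda\Phi.$$
This matrix is nonsingular by (\ref{eqsum}). Applying $\Pi\Lambda$ to (\ref{eqint}) gives
$F_{\bv f'}T=T(F+\bv u\bv v^T)$. The range of $\Gamma\Sigma$ lies in $\Y$, so (\ref{eqret}) gives
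$$T\,\Psi\Gamma\Sigma=\Pi\Lambda\Gamma\Sigma=\Pi\Sigma=I.$$
Hence $T^{-1}=\Psi\Gamma\Sigma$. Each of $T$ and $T^{-1}$ is a product of three fast matrices, all computed in $\tO(n)$ flops.
\end{proof}

\begin{corollary}\label{corank}
For an arbitrary $n\times n$ matrix $A$, its Frobenius form $F=WAW^{-1}$ and the entries of $W$ and $W^{-1}$ can be maintained
deterministically in $\tO(n^2)$ flops per rank-one update of $A$.
\end{corollary}
\begin{proof}
For the update $A+\bv a\bv b^T$ apply Theorem \ref{thone} with $\bv u=W\bv a$ and $\bv v^T=\bv b^TW^{-1}$.
Compute $TW$ column by column and $W^{-1}T^{-1}$ row by row.
\end{proof}

\section{Maintenance of the characteristic polynomial}\label{sdyn}

\subsection{Arbitrary matrices and matrix pencils}

We treat pencils $C-xB$, which we need in Section \ref{sapp}. For $C=I$ and $B=A$ the determinant of the pencil
is the characteristic polynomial of $A$ with its coefficients reversed, and $(C-xB)^{-1}=\sum_{t\ge0}A^tx^t$.
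Postponing work on dense matrices is a common device in dynamic linear algebra \cite{S04},
and the scheduling at the end of the next proof is the global rebuilding of \cite{Ov83}.

\begin{theorem}\label{thall}
Let $B$ and $C$ be $n\times n$ matrices over any field, with $C$ nonsingular. After $\tO(n^\omega)$ flops of preprocessing, a
deterministic algorithm performs each of the following operations in $\tO(n^{(\omega+1)/2})$ flops in the worst case.

(i) {\em Update.} Given $i$, $j$ and scalars $\beta$ and $\gamma$, add $\beta$ and $\gamma$ to the $(i,j)$th entries of $B$ and $C$,
respectively, and output $\det(C-xB)$ and the invariant factors of $C^{-1}B$. If $C$ would become singular, refuse the
update and change nothing.

(ii) {\em Query.} Given $i$ and $j$, output the first $n$ coefficients of the $(i,j)$th entry of the power series $(C-xB)^{-1}$.

In particular the characteristic polynomial and the invariant factors of an arbitrary matrix can be maintained under
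entry updates within this bound.
\end{theorem}
\begin{proof}
We maintain the scalar $\det C$, a Frobenius matrix $F$ given by its chain, and nonsingular matrices $P$ and $Q$ over $\K$ such that
\begin{equation}\label{eqinv}
P\,(C-xB)\,Q=I-xF.
\end{equation}
After $s$ updates these matrices are stored as the products
\begin{equation}\label{eqlist}
P=L_s\cdots L_1P_0,\qquad Q=Q_0T_1^{-1}\cdots T_s^{-1},
\end{equation}
where $P_0$ and $Q_0$ are given by their entries and the other factors are fast. Preprocessing applies Theorem \ref{thsto} to
$C^{-1}B$ and sets $P_0=WC^{-1}$ and $Q_0=W^{-1}$. To compute a column of $P$ or a row of $Q$, we read it from $P_0$ or $Q_0$
and apply $s$ fast matrices. This takes $\tO((s+1)n)$ flops.

(a) {\em Update.} Compute $\bv u=P\bv e_i$, $\bv q^T=\bv e_j^TQ$ and $\theta=1+\gamma\bv q^T\bv u$.
The update turns the right-hand side of (\ref{eqinv}) into
$$(I+\gamma\bv u\bv q^T)-x(F+\beta\bv u\bv q^T)$$
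and multiplies $\det C$ by $\theta$. We refuse it if $\theta=0$. Otherwise the matrix
$E=I-(\gamma/\theta)\bv u\bv q^T$ is the inverse of $I+\gamma\bv u\bv q^T$, and
$$E(F+\beta\bv u\bv q^T)=F+\bv u\bv v^T\qquad\text{for}\qquad\bv v^T=(\beta\bv q^T-\gamma\bv q^TF)/\theta.$$
Theorem \ref{thone} gives $T$ and the new Frobenius matrix $T(F+\bv u\bv v^T)T^{-1}$.
Appending $L_{s+1}=TE$ and $T_{s+1}^{-1}=T^{-1}$ to (\ref{eqlist}) restores (\ref{eqinv}).
The new chain consists of the invariant factors of $C^{-1}B=QFQ^{-1}$. We multiply them along a binary tree in $\tO(n)$ flops
and obtain $\det(C-xB)=\det C\,\det(I-xF)$.

(b) {\em Query.} By (\ref{eqinv}) the required coefficients are $\bv e_i^TQF^tP\bv e_j$ for $t<n$. They form the vector
$K_n(P\bv e_j)^TQ^T\bv e_i$, which we compute by Lemma \ref{lebasic} and Theorem \ref{thtr}.

(c) {\em Restart.} Both operations take $\tO((s+1)n)$ flops, so it remains to keep $s$ small.
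Let $k=2\lceil n^{(\omega-1)/2}\rceil$ and divide the accepted updates into rounds of $k$.
In each round we prepare a second copy of the data structure, starting from the pencil as it was at the beginning of the round.
For this purpose we keep a lagging copy of $B$ and $C$. During the first half of the round we run the preprocessing,
performing the fraction $2/k$ of it per update. During the second half we apply the updates of the round to the second copy,
two for each arriving update. At the end of the round this copy is up to date, and it serves the next round.
Thus $s\le2k$ at all times, and every operation takes $\tO(nk+n^\omega/k)=\tO(n^{(\omega+1)/2})$ flops.
\end{proof}

\subsection{Transformation of the multipliers into Toeplitz-like matrices}

So far we have used only that each multiplier is fast. Next we use the displacement equations (\ref{eqdisp}).
Consecutive multipliers share an operator matrix, so the product rule of \cite[Section 4]{P13} applies to the whole list.

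\begin{lemma}\label{letoep}
Let $F_0,\dots,F_k$ be $n\times n$ Frobenius matrices with
$F_s=T_s(F_{s-1}+\bv u_s\bv v_s^T)T_s^{-1}$ for $s=1,\dots,k$, where the vectors $\bv u_s$, $\bv v_s$ and the fast matrices
$T_s$, $T_s^{-1}$ are given. Suppose that each of $F_0$ and $F_k$ has at most $k$ blocks, and write $S=T_k\cdots T_1$.
Then generators of length at most $3k$ for $Z_1S-SZ_0$ and $Z_0S^{-1}-S^{-1}Z_1$ can be computed in $\tO(nk^2)$ flops.
\end{lemma}
\begin{proof}
We have $F_sT_s-T_sF_{s-1}=T_s\bv u_s\bv v_s^T$. Multiply this by $T_k\cdots T_{s+1}$ on the left and by $T_{s-1}\cdots T_1$
on the right. The sum over $s$ telescopes to
$$F_kS-SF_0=\sum_{s=1}^k(T_k\cdots T_s\bv u_s)(\bv v_s^TT_{s-1}\cdots T_1).$$
Now change the operator matrices by writing
$$Z_1S-SZ_0=(F_kS-SF_0)+(Z_1-F_k)S-S(Z_0-F_0).$$
A Frobenius matrix differs from $Z_0$ and from $Z_1$ only in the last columns of its blocks. So each of $Z_1-F_k$ and $Z_0-F_0$
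has at most $k$ nonzero columns, and each of the three terms has a generator of length at most $k$.
To compute these generators we multiply $O(k)$ vectors by at most $k$ fast matrices each. Finally
$$Z_0S^{-1}-S^{-1}Z_1=-S^{-1}(Z_1S-SZ_0)S^{-1},$$
and so the second generator takes $O(k)$ more such multiplications.
\end{proof}

\begin{theorem}\label{thfew}
Let $C=I$ be fixed, and suppose that $B=A$ has at most $n^{1/(4-\omega)}$ invariant factors at all times.
Then the updates and the queries of Theorem \ref{thall} can be performed deterministically in
$\tO(n^{1+1/(4-\omega)})$ flops in the worst case.
\end{theorem}
\begin{proof}
Let $k=\lceil n^{1/(4-\omega)}\rceil$. Since $\omega<3$, we may assume that $3k\le n$. Now $\gamma=0$ in every update, and so
$L_s=T_s$ in (\ref{eqlist}). We replace part (c) of the previous proof as follows.

Let $S$ be the product of the $k$ multipliers created in a round of $k$ updates. In the course of the next round we compute the entries of
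$SP_0$ and $Q_0S^{-1}$, spreading the work evenly over its updates. By Lemma \ref{letoep} and Theorem \ref{thbjs} this takes
$\tO(nk^2+n^2k^{\omega-2})$ flops in all. When that round ends, the two matrices replace $P_0$ and $Q_0$, and we delete the
$k$ multipliers from the lists. This changes neither $P$ nor $Q$, so the later multipliers remain valid.
The lists never hold more than $2k$ factors. Hence every operation takes
$\tO(nk+n^2k^{\omega-3})=\tO(n^{1+1/(4-\omega)})$ flops.
\end{proof}

\section{Applications to graphs and to singular pencils}\label{sapp}

The algorithms of this section are randomized. We allow any polynomial number of operations, and ``with high probability''
means that all answers are correct and all time bounds hold with probability at least $1-n^{-c}$ for a prescribed constant $c$.
We use the Schwartz--Zippel lemma: a nonzero polynomial of degree $d$ vanishes at a uniformly random point of $\Omega^m$ with
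probability at most $d/|\Omega|$, for any finite set $\Omega\subseteq\K$.

In each case the correct answers are determined by the input. Up to the first error, even an adversary who sees the answers
therefore issues the same operations as against an error-free algorithm. So it suffices to bound the failure probability for a
fixed input and to sum over the operations.

For graphs we let $\K=\Omega$ be a prime field of sufficiently large order $n^{O(1)}$, so that a flop takes $\tO(1)$ time.
Here $\omega$ can be any number that exceeds the exponent of matrix multiplication over $\mathbb C$ and is less than $3$.
Indeed this exponent is the same over $\mathbb Q$ \cite[Section 15.3]{BCS97}, and a fixed bilinear algorithm over $\mathbb Q$ is valid modulo
all large primes.

\subsection{Exact distances}

We use the encoding of a digraph by a generic matrix from \cite{KS23}.

\begin{corollary}\label{codist}
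After preprocessing in time $\tO(n^\omega)$, one can insert an edge into an unweighted digraph with $n$ vertices, delete an edge,
or report the exact distance between two given vertices, in worst-case time $\tO(n^{1+1/(4-\omega)})$ with high probability.
\end{corollary}
\begin{proof}
Choose independent random values $\rho_{ij}\in\K$ for all pairs $(i,j)$. Let $a_{ij}=\rho_{ij}$ if $i=j$ or $(i,j)$ is an edge,
and let $a_{ij}=0$ otherwise. A change of an edge is an entry update of $A=(a_{ij})$.

Fix a digraph. The discriminant of $\det(xI-A)$ is a polynomial of degree at most $n(n-1)$ in the $\rho_{ij}$.
It is nonzero, since it becomes $\prod_{i<j}(\rho_{ii}-\rho_{jj})^2$ when we set the other variables to zero.
So with probability at least $1-n^2/|\K|$ the matrix $A$ has distinct eigenvalues, and hence one invariant factor.
Thus Theorem \ref{thfew} applies.

The entry $(A^t)_{ij}$ vanishes if $t$ is less than the distance from $i$ to $j$. If $t$ equals the distance, then $t<n$, and
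this entry is a sum of distinct monomials of degree $t$, one for each shortest path. It then vanishes with probability
less than $n/|\K|$. So we make one query and report the index of the first nonzero coefficient, or $\infty$ if there is none.
\end{proof}

\subsection{Singular pencils and exact matching}

Randomization removes the assumption that $C$ is nonsingular. We adapt the bordering that Sankowski \cite{S07}
used to maintain the rank of a matrix.

\begin{theorem}\label{thsing}
Let $M(x)=M_0+xM_1$ be an arbitrary $n\times n$ pencil, and suppose we can sample from a set $\Omega\subseteq\K$ of
sufficiently large size $n^{O(1)}$. After $\tO(n^\omega)$ flops of preprocessing, $\det M(x)$ can be maintained under
entry updates of $M_0$ and $M_1$ in $\tO(n^{(\omega+1)/2})$ flops per update in the worst case, with high probability.
\end{theorem}
\begin{proof}
Sample a scalar $x_0$ and the entries of two $n\times n$ matrices $X$ and $Y$ from $\Omega$. For $0\le j\le n$ let $D_j$ be the
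$n\times n$ matrix $\diag(I_j,0)$, and write
$$N_j(x)=\begin{pmatrix}M(x_0+x)&X&0\\0&I&D_j\\Y&0&I\end{pmatrix}.$$
Passing to the Schur complement shows that $\det N_j(x)=\det(M(x_0+x)+XD_jY)$.

Let $n-\nu$ be the rank of $M(x)$ over $\K(x)$. If $j<\nu$, then $N_j(0)$ is singular. If $j\ge\nu$, then $\det N_j(0)$ is a nonzero
polynomial of degree at most $2n$ in $x_0$ and the entries of $X$ and $Y$, because $XD_jY$ ranges over all matrices of rank at
most $j$. Hence with high probability $N_j(0)$ is nonsingular exactly for $j\ge\nu$.

We apply Theorem \ref{thall} to $N_j(x)$ and keep $j=\nu$, computing the initial value from the rank of $M(x_0)$.
An entry update of $M$ changes $\nu$ by at most $1$, and a change of $j$ by $1$ is an entry update of $N_j$.
So first increase $j$ by $1$ unless $j=n$, then apply the given update, and then decrease $j$ until $j=0$ or the algorithm refuses.
This takes at most five updates of $N_j$. If $j>0$ in the end, output $0$. Otherwise we have the polynomial $\det M(x_0+x)$,
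and we shift its variable back in $\tO(n)$ flops.
\end{proof}

In the {\em exact matching} problem the edges of a graph are red or blue, and one asks for a perfect matching with a
prescribed number of red edges.

\begin{corollary}\label{comatch}
Let an undirected graph with $n$ vertices undergo insertions and deletions of red and blue edges. The set of all $t$ such that
it has a perfect matching with exactly $t$ red edges can be maintained in worst-case time $\tO(n^{(\omega+1)/2})$ per update,
with high probability.
\end{corollary}
\begin{proof}
We may assume that $n$ is even. We use the standard Pfaffian encoding (cf. \cite{MVV87}). Choose independent random values $\rho_{ij}$
for $i<j$. Let $M(x)$ be the skew-symmetric matrix whose $(i,j)$th entry, for $i<j$, is $x\rho_{ij}$ for a red edge,
$\rho_{ij}$ for a blue edge, and $0$ if there is no edge. The coefficient of $x^t$ in its Pfaffian is a signed sum of distinct
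monomials of degree $n/2$, one for each perfect matching with $t$ red edges. With high probability it is therefore nonzero
exactly when such a matching exists.

A change of an edge is two entry updates, so Theorem \ref{thsing} maintains $\det M(x)$, the square of the Pfaffian.
If it is nonzero, divide it by its lowest term and take the square root of the resulting power series by Newton's iteration,
in $\tO(n)$ flops. Restoring half of the removed power of $x$ gives the Pfaffian up to a nonzero constant factor.
\end{proof}

In particular this maintains the minimum cost of a perfect matching for edge costs $0$ and $1$.

\section{A barrier at the exponent 3/2}\label{slow}

Consider the following problem over the Boolean semiring, where $t=\lceil\sqrt n\rceil$.
At Stage 1 we receive an $n\times n$ matrix $U$ and a $t\times n$ matrix $V$.
At Stage 2 we receive indices $i_1,\dots,i_t$. At Stage 3 we receive an index $j$ and must output the vector
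$\big(\bigvee_{l=1}^tU_{m,i_l}V_{l,j}\big)_{m=1}^n$.
The Mv-hinted Mv conjecture of \cite{BNS19}, for this value of $t$, implies that no algorithm spends polynomial time
at Stage 1, time $O(n^{2-\epsilon})$ at Stage 2 and time $O(n^{3/2-\epsilon})$ at Stage 3 for a constant $\epsilon>0$.
The following reduction adds a path to the layered graphs of that paper, so that a single polynomial displays a whole vector.

\begin{theorem}\label{thlow}
Suppose that, over a prime field of order $n^{O(1)}$ exceeding $n$, the characteristic polynomial of a matrix of order $O(n)$
can be maintained with polynomial preprocessing time and worst-case time $O(n^{3/2-\epsilon})$ per entry update,
where $0<\epsilon\le1/2$. Then the above problem can be solved within the three stated time bounds.
\end{theorem}
\begin{proof}
Let $A$ be the adjacency matrix of a digraph with the vertices $s$, $a_1,\dots,a_n$, $b_1,\dots,b_t$, $c_1,\dots,c_n$ and
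$d_1,\dots,d_n$. At Stage 1 create the edge $a_j\to b_l$ whenever $V_{l,j}=1$, the edge $c_i\to d_m$ whenever $U_{m,i}=1$, and the
path $d_n\to\dots\to d_1\to s$. At Stage 2 insert the $t$ edges $b_l\to c_{i_l}$, which takes time $O(n^{2-\epsilon})$.
At Stage 3 insert the edge $s\to a_j$.

Every cycle passes through $s$, so no two cycles are vertex-disjoint, and
$\det(I-xA)=1-\sum x^{\ell}$, where the sum is over the cycles and $\ell$ is the length of the cycle.
A cycle that enters the path at $d_m$ has length $m+4$. Hence the coefficient of $x^{m+4}$ equals
$-\sum_lU_{m,i_l}V_{l,j}$. It is nonzero in the field exactly when the $m$th output bit is $1$.
\end{proof}

\section{Conclusions}\label{scnc}

We have viewed an update of a matrix as a transformation of its structure, from one Frobenius operator matrix to the next.
The multiplier of this transformation can be found and applied in nearly linear time, even when the displacement equation is
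far from determining it. Keeping the multipliers implicit gave deterministic subquadratic maintenance of the characteristic
polynomial of any matrix. Converting their products into Toeplitz-like matrices gave a further speedup for matrices with few
invariant factors, and with it faster maintenance of exact distances in digraphs.

The following questions remain open.

(i) Does the bound of Theorem \ref{thfew} hold for all matrices? With many invariant factors the last change of operator
matrices in Lemma \ref{letoep} increases the displacement rank too much.

(ii) What is the exact exponent of the update time if the exponent of matrix multiplication exceeds $2$?

(iii) Is there a numerically stable counterpart that maintains all eigenvalues of a nonnormal matrix in subquadratic time?

\end{document}
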